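\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\Om}{\Omega}
\def\d{\partial}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\negl}{O(\mu^\infty)}
\newcommand{\tn}{|\!|\!|}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
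\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Global regularity for a Boussinesq-type system at exponentially large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Navier-Stokes-Boussinesq system with fast rotation and strong stratification, in the whole space or on a torus, with Rossby number $\ee$ and with viscosity and diffusivity both equal to $\nu$. The known global regularity results for large data require $\nu$ to be fixed, or no smaller than a small power of $\ee$. We prove that balanced flows stay smooth for all time as soon as $\nu\geq\exp(-\ee^{-1/111})$, with enstrophy and potential vorticity bounded uniformly in time, $\ee$ and $\nu$. This covers the flow generated from rest by any Gevrey force acting for a finite time. It also covers an open set of initial data near any quasi-geostrophic field with bounded potential vorticity; for fixed $\nu$, the size of these data reaches $\ee^{-1}$ up to a power of $|\log\ee|$. The proof uses no dispersion. It rests on the almost monotonicity of a wave action, defined by filtering along particle paths, and of the $L^p$ norms of Ertel's potential vorticity.
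\end{abstract}

\section{Introduction}

\subsection{Geophysical fluids}

The large scales of the atmosphere and of the oceans are shaped by the rotation of the Earth and by the stable stratification of the density (see \cite{Pedlosky}). When the two effects have comparable strength, a standard model is the following Boussinesq-type system, known as the Primitive System:
\begin{equation}
\begin{cases}
\d_t U+v\cdot\n U-\nu\D U+\frac1\ee\cA U=-\frac1\ee(\n\Phi,0)+f,\\
\div v=0,\\
U_{|t=0}=U_0.
\end{cases}
\label{PE}\tag{$PE_{\ee,\nu}$}
\end{equation}
Here $U=(v,\theta)$ collects the velocity and the temperature fluctuation, $\Phi$ is the geopotential, $f$ is an external force, and
$$
\cA U=(-v^2,\ v^1,\ F^{-1}\theta,\ -F^{-1}v^3).
$$
The Rossby number is $\ee$ and the Froude number is $\ee F$, with $F>0$ fixed. As in \cite{FCsharp}, the viscosity and the thermal diffusivity are taken equal. The domain $\DD$ is $\R^3$ or a torus $\T^3$ with arbitrary periods. On the torus, $U_0$ and $f$ have zero mean.

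In real flows $\ee$ is about $10^{-1}$ or $10^{-2}$, while the Reynolds number $1/\nu$ is of order $10^{10}$ or more. The regime of physical interest is thus one where $1/\ee$ is comparable to the \emph{logarithm} of the Reynolds number. We ask whether rotation and stratification still prevent singularities when $1/\ee$ is only a power of this logarithm.

\subsection{Strong solutions}

Since $\cA$ is constant and skew-symmetric, the local theory is that of the Navier-Stokes system. For divergence-free $U_0\in H^3$ and $f\in C^\infty(\R;H^\infty)$ there is a unique maximal solution $U\in C([0,T^*[;H^3)$. It is smooth for $t>0$, and for $s\geq0$,
\begin{equation}
\frac{d}{dt}\|U\|_{H^s}\leq C_s\|\n U\|_{L^\infty}\|U\|_{H^s}+\|f\|_{H^s},
\label{Hs}
\end{equation}
with $C_s$ independent of $\ee$ and $\nu$. In particular the solution continues as long as $\|\n U\|_{L^\infty}$ is bounded. When $f=0$, the quantity $\|U(t)\|_{L^2}^2+2\nu\int_0^t\|\n U\|_{L^2}^2$ is constant.

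\subsection{The QG/osc decomposition, earlier results}

We view three-dimensional vectors as four-dimensional ones with zero last component, and $\div$, $\curl$ act on the first three components. Let $\PP^\perp=\n\D^{-1}\div$, let $\PP=I-\PP^\perp$ be the Leray projector, and set $\cL=\PP\cA\PP$. With $\D_F=\d_1^2+\d_2^2+F^2\d_3^2$, define
$$
\Om(U)=\d_1v^2-\d_2v^1-F\d_3\theta,\qquad \cQ U=(-\d_2,\d_1,0,-F\d_3)\D_F^{-1}\Om(U),\qquad \cP=\PP-\cQ.
$$
The function $\Om(U)$ is the (linear) potential vorticity. The orthogonal projectors $\cQ$ and $\cP$ give the quasi-geostrophic and the oscillating parts of a divergence-free field. One has $\cL\cQ=0$, and on the range of $\cP$ the symbol of $\cL$ has the eigenvalues $\pm i(\xi_1^2+\xi_2^2+F^2\xi_3^2)^{1/2}/(F|\xi|)$; see \cite{FCsharp}. (On the constants of the torus, $\PP=\cP=I$ and $\cL=\cA$.) Hence, on the range of $\cP$, the self-adjoint operator $\Lambda=i\cL$ satisfies
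\begin{equation}
\operatorname{spec}\Lambda\subset[-\omega_1,-\omega_0]\cup[\omega_0,\omega_1],\qquad \omega_0=\min(1,F^{-1}),\quad\omega_1=\max(1,F^{-1}).
\label{gap}
\end{equation}

As $\ee\to0$, the part $\cQ U$ approaches a solution of the quasi-geostrophic system
$$
\d_t\Om+v\cdot\n\Om-\nu\D\Om=0,\qquad U=\cQ U,
$$
which is globally regular. Global regularity for \eqref{PE} with fixed $\nu$ and small $\ee$ was obtained by Chemin \cite{Chemin} for $F=1$ and well-prepared data, and by Gallagher \cite{Gallagher} and Babin, Mahalov and Nicolaenko \cite{BMN} on the torus. In $\R^3$, with $F\neq1$, it was obtained by Charve \cite{FC04} through the dispersive method of \cite{CDGG}.

Later works looked for the largest admissible data \cite{IMT,FCPAA,FCsharp,FCcrit}. In \cite{FCsharp}, which is our starting point, the quasi-geostrophic part has arbitrary fixed size, and the oscillating part may have size $c\,\ee^{-\delta/2}$ in $\dot H^{\frac12+\delta}$, with $\delta<\frac14$. The proof compares $U$ with the limit solution for all times, through Gronwall's lemma. If one keeps track of $\nu$, it requires $\ee$ to be exponentially small in a power of the Reynolds number.

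For vanishing viscosity, Charve and Ngo \cite{CN} used dispersion to treat a purely horizontal viscosity of size $\ee^\alpha$, with $\alpha$ small. Without viscosity, or for regularized vortex patches, the lifespan is known to tend to infinity as $\ee\to0$, with lower bounds given by iterated logarithms of $1/\ee$ \cite{BB,Dutrifoy,FCpatch}. We know of no global regularity result for large three-dimensional solutions of \eqref{PE} in which $\nu$ is smaller than every power of $\ee$.

A second line of work concerns \emph{balanced} flows, in which the oscillating part is slaved to the quasi-geostrophic part and there are almost no free waves \cite{Lorenz,Kreiss,Vanneste}. Temam and Wirosoetisno \cite{TW1,TW2} constructed exponentially accurate slow manifolds for the hydrostatic primitive equations, and proved their stability at fixed viscosity. For those equations global regularity is known beforehand \cite{CT}, and the exponential estimates use Gevrey bounds that depend on $\nu$.

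\subsection{Statement of the results}

Throughout the article we write
$$
\mu=\ee\nu\quad\mbox{(the Ekman number)},\qquad\la=\log(1/\mu).
$$
In our first result the fluid starts from rest, and no structure is imposed on the force.

\begin{thm}\label{ThA}
Let $F>0$, and let $f\in C^\infty(\R;H^\infty(\DD))$ vanish for $t\notin[0,T_f]$. Assume that, for some $B$,
\begin{equation}
\|\d_{t,x}^\alpha f(t)\|_{L^2}\leq B^{|\alpha|+1}(|\alpha|!)^2\qquad\mbox{for all }\alpha\in\mathbb N^4,\ t\in\R.
\label{Gevf}
\end{equation}
There exist $\ee_0,C_f>0$, depending only on $f$, $F$ and $\DD$, such that if
$$
0<\ee\leq\ee_0\qquad\mbox{and}\qquad\exp(-\ee^{-1/111})\leq\nu\leq1,
$$
then the solution of \eqref{PE} with $U_0=0$ is global and smooth. For all $t\geq0$,
$$
\|U(t)\|_{H^1}+\|\Om(U(t))\|_{L^\infty}\leq C_f,\qquad\|\n U(t)\|_{L^\infty}\leq C_f\la,\qquad\|\cP U(t)\|_{L^2}\leq\ee\la^{20}.
$$
Without \eqref{Gevf}, the same conclusion holds for $\ee^\beta\leq\nu\leq1$, where $\beta>0$ is arbitrary and $\ee_0$ also depends on $\beta$.
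\end{thm}

The second result concerns the Cauchy problem. Fix a smooth radial function $\chi:\R^3\to[0,1]$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$.

\begin{thm}\label{ThB}
Let $F>0$ and $f=0$. There exist $\mu_0,C>0$, depending only on $F$ and $\DD$, with the following property. Assume that
$$
\ee\nu\leq\mu_0\qquad\mbox{and}\qquad\nu\leq M\leq\ee^{-1}\la^{-110}.
$$
Let $G=\cQ G$ satisfy $\|G\|_{L^2}+\|\Om(G)\|_{L^2\cap L^\infty}\leq M$, and set $G_\mu=\chi(\mu^{\frac12}\la^{15}D)G$. Then there is a smooth divergence-free field $U_0^b$, with
$$
\cQ U_0^b=G_\mu,\qquad\|\cP U_0^b\|_{H^1\cap W^{1,\infty}}\leq C\ee M^2\la^{19},
$$
such that every divergence-free $U_0$ with $\|U_0-U_0^b\|_{H^3}\leq M\mu^{31}$ generates a global strong solution of \eqref{PE}. For all $t\geq0$,
$$
\|U(t)\|_{H^1}+\|\Om(U(t))\|_{L^\infty}\leq CM,\qquad\|\n U(t)\|_{L^\infty}\leq CM\la,\qquad\|\cP U(t)\|_{L^2}\leq\ee M^2\la^{20}.
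$$
\end{thm}

\begin{rem}
\begin{enumerate}
\item For fixed $\nu$, Theorem \ref{ThB} reaches data of size $c\,\ee^{-1}|\log\ee|^{-110}$. Up to the logarithm, this is the whole range in which the Rossby number $M\ee$ of the flow is small. The potential vorticity of $G$ may be a vortex patch with an arbitrarily rough boundary.
\item The rate of energy dissipation $\nu\|\n U\|_{L^2}^2$ is $O(\nu)$ at all times. For these solutions of the full system, this proves the absence of a direct energy cascade predicted by Charney \cite{Charney}. It also shows that they keep most of their energy during a time of order $1/\nu$, which may be exponentially long.
\item The value $F=1$ is allowed, and there is no non-resonance condition on the torus.
\end{enumerate}
\end{rem}

\begin{rem}
Theorem \ref{ThB} does not contain the results of \cite{FCsharp}: the oscillating part may be large, but its free (non-slaved) component must be small. The equality of viscosity and diffusivity is essential in Section \ref{SecPV}. The numerical exponents are not optimized. We expect that some logarithmic relation between $\ee$ and $\nu$ is needed for the above bounds, because balanced flows emit waves of amplitude $e^{-c/\ee}$ \cite{VY}, which the flow can then carry to small scales \cite{BM}. We do not prove this.
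\end{rem}

Let us describe the proof. At the dissipative scale $\nu^{1/2}$, the operator $v\cdot\n$ has size $\nu^{-1/2}$, which is far larger than $1/\ee$. There is therefore no separation of time scales at a fixed point of space. The separation survives along particle paths, as long as $\|\n U\|_{L^\infty}$ is bounded by a power of $\la$. Under this bound we prove two facts.
\begin{itemize}
\item The free waves can be isolated by filtering in time along the trajectories. They carry a positive quadratic quantity, the wave action, which is nonincreasing up to cubic terms and to errors smaller than any power of $\mu$. So they stay small far beyond the viscous time.
\item While the free waves are small, the $L^p$ norm of Ertel's potential vorticity is almost nonincreasing, for $p$ as large as $\la$. This gives back $\|\n U\|_{L^\infty}\leq C\la$ and closes the argument.
\end{itemize}

Several ingredients come from earlier work. The potential vorticity is Ertel's \cite{Ertel}. The smoothness in time of particle paths in a rough flow goes back to Chemin \cite{Chemin92}. Our balanced states are a Lagrangian form of the conditions of Lorenz \cite{Lorenz} and Kreiss \cite{Kreiss}, and producing balance by a slow ramp is a known numerical device \cite{VD}. The expression of wave action through particle displacements is that of Andrews and McIntyre \cite{AM}. Filtering along trajectories is used in oceanography to separate waves from mean flows \cite{Shak}. What we add is a quantitative form of these ideas, accurate beyond all orders, for a viscous flow that may be rough down to the dissipative scale.

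The article is organized as follows. Section \ref{SecLag} describes the solution along the trajectories on short time windows. Section \ref{SecMon} contains the two monotonicity estimates and the resulting criterion for global existence. The theorems are proved in Sections \ref{SecA} and \ref{SecB}. Two lemmas on Fourier multipliers are given in the appendix.

\section{Lagrangian estimates and balanced states}\label{SecLag}

\subsection{Notations}

In Sections \ref{SecLag} and \ref{SecMon} we take $f=0$ and assume that
\begin{equation}
\nu\leq1,\qquad\ee\leq\la^{-110},\qquad\la\mbox{ is large enough}.
\label{Hyp}
\end{equation}
In particular $\mu\leq\min(\ee,\nu)$. The constants $c,C$ depend only on $F$ and $\DD$. We write $\negl$ for a quantity bounded by $C_k\mu^k$ for every $k$, uniformly under the stated assumptions. We set
\begin{equation}
\begin{gathered}
n=\lceil\la^{3/2}\rceil,\qquad R=\la^2,\qquad S=\la^3,\qquad\tau=\ee S/4,\qquad t_1=\ee\la^{29},\\
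K_0=\mu^{-\frac12}\la^{-13},\qquad K=\la^2K_0.
\end{gathered}
\label{param}
\end{equation}
Thus $\mu K^2=\la^{-22}$, and $2^{-n}$, $e^{-cR^2}$, $e^{-cS^2/R^2}$ are all $\negl$.

We write $D_t=\d_t+v\cdot\n$ and $(u|w)=\int u\cdot\bar w\,dx$, and we use the norms
$$
\|u\|_Y=\|u\|_{L^2}+\|u\|_{L^\infty},\qquad\|u\|_E=\|u\|_{L^2}+\|\n u\|_Y.
$$
Let $J=\chi(D/K)$, and let $\cH$ be the space of complex $L^2$ functions with spectrum in $\{|\xi|\leq2K\}$. An element of $\cH$ which is $\negl$ in $L^2$ is so in every Sobolev norm. A \emph{multiplier of order zero} has a symbol that is smooth and homogeneous of degree $0$ outside the origin. By Lemma \ref{LemLog}, its norm on $\cH$ is at most $C\la$ for $Y$ and for $E$.

Finally, let $\rho\geq0$ be any weight such that $\|\rho u\|_{L^2}\leq\|u\|_Y$ for all $u$. It will be chosen in Section \ref{SecPV}, and no constant depends on it. We put
\begin{equation}
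[u]=\sup_{h\neq0}\frac{\|\rho\,(u(\cdot+h)-u)\|_{L^2}}{|h|}+\mu^{20}\|u\|_{L^2}.
\label{defw}
\end{equation}
Directly from the definition,
\begin{equation}
c\|\rho\n u\|_{L^2}\leq[u]\leq\|\n u\|_Y+\mu^{20}\|u\|_{L^2},\qquad[uw]\leq\|u\|_{L^\infty}[w]+\|w\|_{L^\infty}[u].
\label{propw}
\end{equation}
By Lemma \ref{LemW}, multipliers of order zero also have norm at most $C\la$ on $\cH$ for $[\,\cdot\,]$.

\subsection{Smoothing effect}

We first show that a Lipschitz bound confines the solution to frequencies at which viscosity is slower than rotation. The constant $C_1$ below is fixed in the proof of Lemma \ref{LemSm}.

\begin{defi}
A solution $U$ is \emph{controlled} at time $t$ if $\|U(t)\|_E\leq\la^2$ and
$$
b_k(t):=\max_{|\alpha|=k}\|\d^\alpha\n U(t)\|_Y\leq\la^2\,k!\,(C_1K_0)^k\qquad\mbox{for }0\leq k\leq n+1.
$$
\end{defi}

\begin{lem}\label{LemSm}
If $\|U\|_E\leq\la^2$ on $[0,T]$, then $U$ is controlled on $[t_1,T]$. If moreover $U(0)$ has spectrum in $\{|\xi|\leq K_0/2\}$, then $U$ is controlled on $[0,T]$.
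\end{lem}

\textbf{Proof:} Let $u=\d^\alpha U$ with $|\alpha|=k\geq1$, and let $r=v\cdot\n u-\d^\alpha(v\cdot\n U)$. Then
$$
\d_tu+\PP(v\cdot\n u)-\nu\D u+\ee^{-1}\cL u=\PP r,\qquad\|\n v\|_{L^\infty}\|u\|_Y+\|r\|_Y\leq C\beta_k,
$$
where $\beta_k=\sum_{i=1}^k\binom ki b_{i-1}b_{k-i}$. Let $\cK_j(t)$ be the kernel on $\R^3$ of $T_j(t)=\n\dot\D_je^{t(\nu\D-\cL/\ee)}\PP$. The symbol of $\cL$ is skew-Hermitian, so each derivative of $e^{-t\cL(\xi)/\ee}$ on the unit annulus costs at most a factor $C(1+t/\ee)$. Rescaling, and estimating the symbols in $H^3$, we get
$$
\|\cK_j(t)\|_{L^1}+\big\||x|\n\cK_j(t)\big\|_{L^1}\leq C2^je_j(t),\qquad e_j(t)=(1+t/\ee)^3e^{-c\nu4^jt}.
$$
For fixed $t$, the function $w(t')=T_j(t-t')u(t')$ satisfies
$$
(\d_{t'}+v\cdot\n)w(x)=\int\big(v(x)-v(y)\big)\cdot\n\cK_j(t-t',x-y)\,u(y)\,dy+T_j(t-t')r(x).
$$
Let $h=\ee\la^{27}$. Transport by $v$ preserves the $Y$ norm, so for $t\geq h$,
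\begin{equation}
\|\n\dot\D_ju(t)\|_Y\leq C2^j\Big(e_j(h)\,b_{k-1}(t-h)+\int_0^he_j(t')\,\beta_k(t-t')\,dt'\Big).
\label{dyad}
\end{equation}
We have $\nu K_0^2h=\la$ and $\mu K_0^2=\la^{-26}$. Therefore
$$
\sum_{2^j\geq K_0}2^je_j(h)\leq K_0,\qquad\sum_{2^j\geq K_0}2^j\int_0^\infty e_j\leq CK_0\,\ee\la^{104}.
$$
Using Bernstein's inequality for the remaining frequencies, we obtain
$$
b_k(t)\leq CK_0\sup_{[t-h,t]}\big(b_{k-1}+\ee\la^{104}\beta_k\big).
$$
Suppose that the required bounds hold on $[t-h,t]$ up to order $k-1$. Since $\binom ki(i-1)!(k-i)!=k!/i$, we have $\beta_k\leq\la^4k\,k!\,(C_1K_0)^{k-1}$. As $\ee\la^{106}k\leq1$, the bound of order $k$ follows at time $t$ with $C_1=2C$. By induction it holds on $[kh,T]$, and $(n+1)h\leq t_1$.

Under the additional assumption, $\dot\D_ju(0)=0$ for $2^j\geq K_0$. For $t<h$ we then integrate from time $0$, and the first term of \eqref{dyad} is absent. $\blacksquare$

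\subsection{The system along the trajectories}

Fix a time $t_0$. Let $X(s,x)$ solve $\d_sX=\ee\,v(t_0+\ee s,X)$ with $X(0,x)=x$, and define
$$
V=U(t_0+\ee s,X),\qquad g=(\n\Phi)(t_0+\ee s,X),\qquad\eta=\int_0^sV\,ds',\qquad Z=(\eta,V,g).
$$
Then $X^i=x_i+\ee\eta^i$ for $i\leq3$, and $\det\n X=1$. Let $(A_{ij})$ be the cofactor matrix of $(\d_jX^i)$. The Eulerian derivative $\d_i$ becomes $\d_i^X=A_{ij}\d_j$, with summation over repeated indices. Note that $\d_i^Xh$ is the Jacobian determinant of $X$ with $X^i$ replaced by $h$, and that $\d_jA_{ij}=0$. System \eqref{PE} and the divergence of its first equation give
\begin{equation}
\begin{cases}
\d_sV+\cA V+g=\mu\,\d_j(A_{ij}A_{ik}\d_kV),\\
\div^XV=0,\qquad\curl^Xg=0,\\
\div^X(g+\cA V)=2\ee\sum\det(\n V^i,\n V^j,\n X^k),
\end{cases}
\label{Lag}
\end{equation}
where the last sum is over the cyclic permutations of $(1,2,3)$. On the torus $g$ has zero mean. Hence $\PP^\perp V=N_2$, $\PP g=N_c$ and $\PP^\perp(g+\cA V)=N_d$, where
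\begin{align*}
N_2&=\n\D^{-1}(\div-\div^X)V,\qquad\qquad N_c=-\D^{-1}\curl\,(\curl-\curl^X)g,\\
N_d&=\n\D^{-1}\Big((\div-\div^X)(g+\cA V)+2\ee\sum\det(\n V^i,\n V^j,\n X^k)\Big).
\end{align*}
Set also
$$
N_1=\mu\PP\d_j(A_{ij}A_{ik}\d_kV)-\PP\cA N_2-N_c,\qquad N_3=N_c+N_d-\PP^\perp\cA N_2.
$$
With $u=\PP V$ and $N=(N_1,N_2,N_3)$, the system takes the form
\begin{equation}
\mathbf LZ:=\big(\d_su+\cL u,\ V-u,\ g+\PP^\perp\cA u\big)=N(Z),\qquad\d_s\eta=V.
\label{Sys}
\end{equation}
We regard $N$ as a polynomial map defined for arbitrary $Z$. One always has $\PP N_1=N_1$ and $\PP N_2=0$. Moreover $N$ is a finite sum of $k$-linear terms of two types, with $m(D)$ of order zero:
\begin{itemize}
\item[(I)] $\ee^{k-1}m(D)|D|^{-1}$ applied to a $k\times k$ minor of $\n Z$, with $k=2,3$;
\item[(II)] $\mu\ee^{k-1}m(D)\d_j$ applied to a product of $k$ entries of $\n Z$, with $1\leq k\leq5$.
\end{itemize}
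The only linear term is $\mu\D\PP V$, in $N_1$.

To each norm or seminorm $\|\cdot\|$ we associate one on polynomials in $s$, by
$$
\tn\textstyle\sum_jZ_js^j\tn=\sum_jS^j\|Z_j\|.
$$

\begin{lem}\label{LemN}
Let $\kappa=\la^{-20}$, and let $\|\cdot\|_*$ be one of $\|\cdot\|_{L^2}$, $\|\n\cdot\|_{L^2}$, $\|\cdot\|_E$. If $Z,Z'\in\cH$ and $\|Z\|_E\leq\la^8$, then
$$
\|JN'(Z)Z'\|_*\leq\kappa\|Z'\|_*,\qquad[\n JN(Z)]\leq\kappa[\n Z],\qquad\|JN_1(Z)-\mu J\D\PP V\|_E\leq C\ee\la^{17}.
$$
The same holds for $\cH$-valued polynomials and the associated norms. For such a polynomial $Z$, one has $JN'(Z(s))=\sum_j(s/S)^jB_j$, where the $L^2$ operator norms of the $B_j$ on $\cH$ have sum at most $\kappa$.
\end{lem}

\textbf{Proof:} Let $Q$ be one of the $k$-linear terms. Put $c_1=\mu K^2$, and $c_k=\ee^{k-1}$ for $k\geq2$. We claim that, for each $i$,
$$
\|JQ(Z_1,\dots,Z_k)\|_*\leq C\la c_k\|Z_i\|_*\prod_{j\neq i}\|Z_j\|_E.
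$$
For type (II) this follows from Bernstein's inequality. For type (I), the gradient of $Q$ is a multiplier of order zero applied to a product of gradients. To estimate $Q$ itself in $L^2$, we write the minor as the divergence of the product of a component of $Z_i$ with the corresponding cofactors. In the same way, \eqref{propw} and Lemma \ref{LemW} give
$$
[\n JQ(Z_1,\dots,Z_k)]\leq C\la c_k\sum_i[\n Z_i]\prod_{j\neq i}\|Z_j\|_E.
$$
The lemma follows, since $C\la(\la^{-22}+\ee\la^8)\leq\kappa$. Multilinear estimates extend to polynomials by expanding the products. $\blacksquare$
\\

From now on $I$ denotes an interval with $0\in I\subset[-S/2,S/2]$, possibly reduced to $\{0\}$.

\begin{lem}\label{LemZ}
If $U$ is controlled on $t_0+\ee I$, then for $s\in I$,
$$
\|Z\|_E\leq C\la^5,\qquad\|(1-J)Z\|_{H^4}=\negl,\qquad\|\mathbf L(JZ)-JN(JZ)\|_{L^2}=\negl.
$$
\end{lem}

\textbf{Proof:} The norms $|h|_r=\sum_{|\alpha|\leq n}r^{|\alpha|}\|\d^\alpha h\|_Y/\alpha!$ are submultiplicative. Take $r=(12C_1K_0)^{-1}$. Then $|\n U|_{2r}\leq2\la^2$ and $|\n^2U|_{2r}\leq C\la^2K_0$. Since $-\D\Phi=\div(\cA U)+\ee\,\d_iv^j\d_jv^i$, Lemma \ref{LemLog} gives $|\n^2\Phi|_{2r}\leq C\la^3$. We also have $\|\n\Phi\|_{L^2}\leq\|\cA U+\ee v\cdot\n v\|_{L^2}\leq C\la^2$.

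As long as $\ee|\n\eta|_r\leq\frac13$, we have $\sum_{1\leq|\alpha|\leq n}r^{|\alpha|}\|\d^\alpha X^i\|_{L^\infty}/\alpha!\leq2r$. Consider the identity between Taylor expansions of order $n$ in $y$,
$$
h(X(x+y))=\sum_\beta\frac{(\d^\beta h)(X(x))}{\beta!}\big(X(x+y)-X(x)\big)^\beta.
$$
As $X$ preserves the measure, it yields $|h\circ X|_r\leq|h|_{2r}$. By the chain rule, $|\n V|_r\leq C\la^2$ and $|\n g|_r\leq C\la^3$, hence $|\n\eta|_r\leq C\la^5$. By continuity, these bounds hold on the whole of $I$. This proves the first estimate.

It follows that $\|\d_i^n\n Z\|_{L^2}\leq C\la^5n!\,r^{-n}$, so that
$$
\|(1-J)Z\|_{H^4}\leq C\la^5K^3\Big(\frac{Cn}{rK}\Big)^n=\negl.
$$
The last estimate follows by applying $J$ to \eqref{Sys}, because the terms of $N$ are bounded multilinear maps from $H^3$ to $L^2$. $\blacksquare$

\subsection{Slow solutions}

We now build approximate solutions of \eqref{Sys} that are polynomials in $s$, and so do not oscillate.

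\begin{prop}\label{PropSlow}
To each $G=\cQ G\in\cH$ with $\|G\|_E\leq\la^4$ one can associate an $\cH$-valued polynomial $\bar Z=(\bar\eta,\bar V,\bar g)$, real if $G$ is real, such that $\bar\eta(0)=0$,
\begin{equation}
\tn\bar Z\tn_E\leq\la^8,\qquad\tn\bar V-G\tn_E\leq C\la^{-8},
\label{slow1}
\end{equation}
and, for $|s|\leq S/2$,
\begin{equation}
\mathbf L\bar Z=JN(\bar Z)+\negl,\qquad\d_s\bar\eta=\bar V+\negl.
\label{slow2}
\end{equation}
The field $\Psi(G):=\PP\bar V(0)$ satisfies $\cQ\Psi(G)=G$ and
\begin{equation}
\|\Psi(G)-G\|_E\leq\ee\la^{19},\quad\|\Psi(G)-\Psi(G')\|_{L^2}\leq2\|G-G'\|_{L^2},\quad[\n\Psi(G)]\leq2[\n G].
\label{slow3}
\end{equation}
\end{prop}

\textbf{Proof:} Let $\pi_n$ be the truncation of polynomials at degree $n$. Given a polynomial $Z$, put $\tilde N=\pi_nJN(Z)$, and define a new polynomial $(\eta,V,g)$ by
\begin{gather*}
u=G+\pi_n\int_0^s\cQ\tilde N_1\,ds'+\sum_{j=0}^n(-\d_s)^j\cL^{-j-1}\cP\tilde N_1,\\
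V=u+\tilde N_2,\qquad g=-\PP^\perp\cA u+\tilde N_3,\qquad\eta=\pi_n\int_0^sV\,ds'.
\end{gather*}
The sum over $j$ is the exact inverse of $\d_s+\cL$ on polynomials of degree at most $n$ with values in the range of $\cP$. On such polynomials $\d_s$ has norm at most $n/S$. The multiplier $\cL^{-1}\cP$ has order zero, and $\la n/S\to0$. So this inverse has norm at most $C\la$ for each of the norms of Lemma \ref{LemN}, including $[\n\,\cdot\,]$.

Since $\cA G$ is a gradient, our map has the form
$$
Z\mapsto(sG,G,-\cA G)+\cT JN(Z),
$$
where $\cT$ is linear, with norm at most $C\la S^2=C\la^7$. By Lemma \ref{LemN} it is a contraction of the ball $\tn Z\tn_E\leq\la^8$ in the space of polynomials of degree at most $n$. Let $\bar Z$ be its fixed point, and $\bar u=\PP\bar V$. Then $\tn\bar V-G\tn_E\leq C\la S\kappa\la^8$, which gives \eqref{slow1}. The errors in \eqref{slow2} are polynomials with no term of degree less than $n$, whose norms are bounded by a power of $\la$. They are thus $O(\la^C2^{-n})$ for $|s|\leq S/2$.

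We have $\Psi(G)-G=\cP\bar u(0)$. The last estimate of Lemma \ref{LemN} gives
$$
\tn\cP\bar u\tn_E\leq C\la\big(\mu K^2\tn\cP\bar u\tn_E+\ee\la^{17}\big),
$$
which proves the first bound in \eqref{slow3}. For the polynomial norm associated with $[\n\,\cdot\,]$, the fixed point equation bounds $\bar Z$ by $CS[\n G]$, and therefore $\cP\bar u$ by $C\la\kappa S[\n G]\leq[\n G]$. This is the third bound. The second one is obtained in the same way, in $L^2$, from the difference of two fixed points. $\blacksquare$

\begin{defi}
If $\|U(t)\|_E\leq\la^2$, we set
$$
G(t)=J\cQ U(t),\qquad d(t)=JU(t)-\Psi(G(t)),\qquad a(t)=\|d(t)\|_{L^2},
$$
and we call $a(t)$ the \emph{imbalance}.
\end{defi}

This is meaningful since $\|G(t)\|_E\leq C\la^3$. The field $d$ is real and $d=\cP d$. It represents the free waves.

\begin{prop}\label{PropComp}
Let $U$ be controlled on $t_0+\ee I$. Let $\bar Z$ be associated with $G(t_0)$, and put $Z'=JZ-\bar Z$ and $d=d(t_0)$. Let
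$$
Z^0=\big((i\Lambda)^{-1}(e^{is\Lambda}-1)d,\ \ e^{is\Lambda}d,\ \ -\PP^\perp\cA e^{is\Lambda}d\big).
$$
Then, for $s\in I$ and for $\|\cdot\|_*=\|\cdot\|_{L^2}$ or $\|\n\cdot\|_{L^2}$,
\begin{equation}
\|Z'\|_*\leq CS\|d\|_*+\negl,\qquad\|Z'-Z^0\|_*\leq C\la^{-11}\|d\|_*+\negl.
\label{comp1}
\end{equation}
If in addition $a(t_0)\leq\mu^2$, then
\begin{equation}
\big\|(\n U)(t_0+\ee s,X(s,\cdot))-\n G(t_0)\big\|_Y\leq\la^{-7}\qquad\mbox{for }s\in I.
\label{comp2}
\end{equation}
\end{prop}

\textbf{Proof:} The function $Z^0$ solves \eqref{Sys} with $N=0$, and $\|Z^0\|_*\leq CS\|d\|_*$. The difference $Z'-Z^0$ solves the same linear system with right-hand side $JN(JZ)-JN(\bar Z)$, up to $\negl$. Its components $u$ and $\eta$ vanish at $s=0$. As $e^{is\Lambda}$ is unitary, Duhamel's formula and Lemma \ref{LemN} give
$$
\sup_I\|Z'-Z^0\|_*\leq CS^2\kappa\sup_I\|Z'\|_*+\negl,
$$
and \eqref{comp1} follows. If $a(t_0)\leq\mu^2$, Bernstein's inequality gives $\|\n Z'\|_Y\leq\mu^{1/2}$. Then \eqref{comp2} follows from \eqref{slow1}, Lemma \ref{LemZ}, and the bound $\|\n V-(\n U)\circ X\|_Y\leq C\ee\la^7$. $\blacksquare$

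\section{Wave action and potential vorticity}\label{SecMon}

\subsection{Filtering along the trajectories}

Let $\sigma_1=\omega_0/2$ and $\sigma_2=2\omega_1$. For a function $h$ of $s$, define
$$
\Pi h=\int_{-S/4}^{S/4}\phi(s)h(s)\,ds,\qquad\phi(s)=\frac{e^{-s^2/R^2}}{2\pi}\int_{\sigma_1}^{\sigma_2}e^{-i\sigma s}d\sigma.
$$
We have $\|\phi\|_{L^1}\leq CR$. If $\omega$ is real, or if $\omega$ is complex with $|\omega|\leq2n/S$, then
$$
\Pi e^{i\omega s}=\frac R{2\sqrt\pi}\int_{\sigma_1}^{\sigma_2}e^{-R^2(\sigma-\omega)^2/4}d\sigma+\negl.
$$
Consequently,
\begin{equation}
\Pi e^{i\omega s}=1+\negl\ \mbox{ if }\omega_0\leq\omega\leq\omega_1,\qquad\Pi e^{i\omega s}=\negl\ \mbox{ if }\omega\leq0\mbox{ or }|\omega|\leq2n/S.
\label{F1}
\end{equation}
We deduce that the filter annihilates polynomials:
\begin{equation}
\sup_{j\geq0}\big|\Pi(2s/S)^j\big|=\negl.
\label{F2}
\end{equation}
Indeed, for $j\leq n$ this follows from Cauchy's inequality on the disc $|\omega|\leq2n/S$ and from $j!\leq n^j$. For $j>n$ it follows from $|2s/S|\leq\frac12$.

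In the rest of this subsection and in the next one, $U$ is controlled on $[t_0-\tau,t_0+\tau]$, so that $I=[-S/4,S/4]$. We write $d=d(t_0)$ and $a=a(t_0)$, and we define the filtered displacement, state and pressure gradient by
$$
(\Xi,W,\Gamma)(t_0)=\Pi Z.
$$
Let $d_+$ be the projection of $d$ on the positive spectrum of $\Lambda$. As $d$ is real, it is the orthogonal sum of $d_+$ and of its complex conjugate. By \eqref{gap}, \eqref{comp1}, \eqref{F1} and \eqref{F2}, for $\|\cdot\|_*=\|\cdot\|_{L^2}$ or $\|\n\cdot\|_{L^2}$,
\begin{equation}
\|W-d_+\|_*+\|\Xi-(i\Lambda)^{-1}d_+\|_*+\|\Gamma+\PP^\perp\cA d_+\|_*\leq C\la^{-9}\|d\|_*+\negl.
\label{polar}
\end{equation}
In particular,
\begin{equation}
a(t_0)\leq2\|W(t_0)\|_{L^2}+\negl.
\label{aW}
\end{equation}

The next proposition is the key point. It says that $\Pi$ acts on nonlinear expressions as a derivation, with no error term that is linear in $a$.

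\begin{prop}\label{PropDer}
Let $\cF$ be a sum of at most $C$ multilinear maps from $H^3$ to $L^2$, of degree at most $5$ and of norm at most $C$. Then
$$
\big\|\Pi\cF(Z)-\cF'(Z(0))\,\Pi Z\big\|_{L^2}\leq\mu^{-12}a^2+\negl.
$$
\end{prop}

\textbf{Proof:} By Bernstein's inequality, $\|Z\|_{H^3}$ and $\tn\bar Z\tn_{H^3}$ are at most $\mu^{-1}$, and
\begin{equation}
\|Z'\|_{H^3}\leq CK^3Sa+\negl\leq\la^{-29}\mu^{-\frac32}a+\negl.
\label{ZH3}
\end{equation}
On the ball of radius $\mu^{-1}$ we have $\|\cF''\|\leq C\mu^{-3}$. Hence
\begin{equation}
\|\cF(Z)-\cF(\bar Z)-\cF'(\bar Z)Z'\|_{L^2}\leq\la^{-50}\mu^{-6}a^2+\negl.
\label{Taylor}
\end{equation}

\emph{Step 1: $Z'$ has almost no component at the frequencies $\sigma_1$ and $\sigma_2$.} For $\sigma\in\{\sigma_1,\sigma_2\}$ and $j\geq0$, set
$$
w_j(s)=(s/S)^je^{-s^2/R^2-i\sigma s},\qquad\fM_j^\sigma=\int_Iw_jZ'\,ds,\qquad\mathfrak m=\sup_{j,\sigma}\|\fM_j^\sigma\|_{L^2}<\infty.
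$$
For $j>n$ we have $\fM_j^\sigma=\negl$, because $|s/S|\leq\frac14$. For $j\leq n$, an integration by parts gives
\begin{equation}
\int_Iw_j\,\d_sZ'\,ds=i\sigma\fM_j^\sigma-\frac jS\fM_{j-1}^\sigma+\frac{2S}{R^2}\fM_{j+1}^\sigma+\negl,
\label{ipp}
\end{equation}
where the term with index $j-1$ is absent if $j=0$. Here $j/S+2S/R^2\leq3/\la$.

By \eqref{Sys}, \eqref{slow2} and \eqref{Taylor} with $\cF=JN$, we have $\d_s\eta'=V'+\negl$ and
$$
\mathbf LZ'=\sum_k(s/S)^kB_kZ'+r,\qquad\|r\|_{L^2}\leq\la^{-50}\mu^{-6}a^2+\negl,
$$
where $\sum\|B_k\|\leq\kappa$ by Lemma \ref{LemN}. Multiply these equations by $w_j$ and integrate over $I$. In view of \eqref{ipp}, $\fM_j^\sigma$ solves the linear system in \eqref{Sys} with $\d_s$ replaced by $i\sigma$, and with right-hand sides bounded by
$$
C(\la^{-1}+\kappa)\,\mathfrak m+\la^{-47}\mu^{-6}a^2+\negl.
$$
This system is triangular. By \eqref{gap}, both $i\sigma$ and $i\sigma+\cL=i(\sigma-\Lambda)$ have inverses bounded by $C$ on $L^2$. We take the supremum over $j$ and $\sigma$ and absorb the first term, which gives
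\begin{equation}
\mathfrak m\leq\mu^{-6}a^2+\negl.
\label{mom}
\end{equation}

\emph{Step 2: conclusion.} We have $s\phi(s)=\frac i{2\pi}e^{-s^2/R^2}(e^{-i\sigma_2s}-e^{-i\sigma_1s})$. So for $j\geq1$,
$$
\Pi\big((s/S)^jZ'\big)=\frac i{2\pi S}\big(\fM_{j-1}^{\sigma_2}-\fM_{j-1}^{\sigma_1}\big).
$$
Write $\cF'(\bar Z(s))=\sum_j(s/S)^j\cF_j$, where $\sum_j\|\cF_j\|_{H^3\to L^2}\leq C\mu^{-4}$. By \eqref{mom},
$$
\big\|\Pi\big(\cF'(\bar Z)Z'\big)-\cF'(\bar Z(0))\,\Pi Z'\big\|_{L^2}\leq C\mu^{-4}K^3\mathfrak m\leq\mu^{-\frac{23}2}a^2+\negl.
$$
By \eqref{F2}, $\Pi\cF(\bar Z)$ and $\Pi Z-\Pi Z'$ are $\negl$, in $L^2$ and $H^3$ respectively. By \eqref{ZH3}, replacing $\bar Z(0)$ with $Z(0)$ costs at most $\mu^{-6}a^2+\negl$. Together with \eqref{Taylor}, this proves the proposition. $\blacksquare$

\subsection{The wave action}

We define the wave action by
$$
\cI=\Im\big(W+\tfrac12\cA\Xi\,\big|\,\Xi\big).
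$$

\begin{prop}\label{PropAct}
If $U$ is controlled on $[t_0-\tau,t_0+\tau]$, then at time $t_0$,
$$
ca^2-\negl\leq\cI\leq Ca^2+\negl,\qquad\frac{d\cI}{dt}\leq\mu^{-14}a^3+\negl.
$$
\end{prop}

\textbf{Proof:} Let $\Xi^0=(i\Lambda)^{-1}d_+$. This field is divergence-free and $\cL\Xi^0=-d_+$. Therefore
$$
\Im\big(d_++\tfrac12\cA\Xi^0\,\big|\,\Xi^0\big)=\tfrac12\Im(d_+|\Xi^0)=\tfrac12(\Lambda^{-1}d_+|d_+),
$$
and the first assertion follows from \eqref{gap} and \eqref{polar}.

We now derive equations for $\Xi$ and $W$. We write $O(\mathfrak e)$ for a term whose $L^2$ norm is at most $C\mu^{-12}a^2+\negl$. Along a given trajectory, $W$ is the convolution in time of $U$ with a fixed kernel. Hence $\ee D_tW=\Pi\d_sV$, and likewise
\begin{equation}
\ee D_t\Xi=\Pi\big(V-V(0)\big)=W+\negl.
\label{eqXi}
\end{equation}
We apply Proposition \ref{PropDer} three times, recalling that $\eta(0)=0$.

First take for $\cF$ the viscous term in \eqref{Lag}. This gives
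\begin{equation}
\ee D_tW+\cA W+\Gamma=\mu\,\d_j\Sigma_j+O(\mathfrak e),\qquad|\Sigma_j-\d_jW|\leq C\ee|\n U||\n\Xi|.
\label{eqW}
\end{equation}

Next take $\cF=\ee^{-1}\n\D^{-1}(\det\n X-1)$, which is $\PP^\perp\eta$ plus terms of type (I). It vanishes on $Z$, so
\begin{equation}
\PP^\perp\Xi=O(\mathfrak e).
\label{eqdiv}
\end{equation}

Finally take $\cF=\PP g-N_c$, which also vanishes on $Z$. The derivative of $\d_i^X$ at $\eta=0$ in the direction $\Xi$ is $\ee\big((\div\Xi)\,\d_i-\d_i\Xi\cdot\n\big)$. Since $g(0)=\n\Phi$ is curl-free, the derivative of $\curl^Xg$ at $Z(0)$ in the direction $\Pi Z$ equals $\curl(\Gamma-\ee\,\Xi\cdot\n\n\Phi)$. Therefore
\begin{equation}
\PP\big(\Gamma-\ee\,\Xi\cdot\n\n\Phi\big)=O(\mathfrak e).
\label{eqcurl}
\end{equation}
On the torus this also holds for the mean value, by \eqref{eqdiv}, because $\int\Gamma=0$ and $\int\Xi\cdot\n\n\Phi=\int\PP^\perp\Xi\cdot\n\n\Phi$.

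The Hessian of $\Phi$ is real and symmetric, so $(\Xi\cdot\n\n\Phi\,|\,\Xi)$ is real. It follows from \eqref{eqdiv}, \eqref{eqcurl} and \eqref{polar} that
$$
|\Im(\Gamma|\Xi)|=\big|\Im\big(\Gamma-\ee\,\Xi\cdot\n\n\Phi\,\big|\,\Xi\big)\big|\leq C\mu^{-12}a^3+\negl.
$$
As $\cA$ is real and skew-symmetric, $\Im(\cA\Xi|W)=\Im(\cA W|\Xi)$. Using $\div v=0$, \eqref{eqXi} and \eqref{eqW}, we find
$$
\ee\frac{d\cI}{dt}=\Im\big(\ee D_tW+\cA W\,\big|\,\Xi\big)+\negl\leq-\mu\Im(\Sigma_j|\d_j\Xi)+C\mu^{-12}a^3+\negl.
$$
The viscous term has the favourable sign. Indeed, by \eqref{polar} for the gradients,
$$
\Im(\Sigma_j|\d_j\Xi)\geq(\Lambda^{-1}\d_jd_+|\d_jd_+)-C(\la^{-9}+\ee\la^2)\|\n d\|_{L^2}^2-\negl\geq-\negl.
$$
We conclude by dividing by $\ee\geq\mu$. $\blacksquare$

\subsection{Ertel's potential vorticity}\label{SecPV}

Let $\varpi=\curl v+\ee^{-1}e_3$ and $\Theta=x_3-\ee F\theta$. They satisfy
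$$
(D_t-\nu\D)\Theta=0,\qquad(D_t-\nu\D)\varpi=\varpi\cdot\n v-(\ee F)^{-1}\n\theta\times e_3.
$$
The last vector is orthogonal to $\n\Theta$. Hence
\begin{equation}
q:=\varpi\cdot\n\Theta-\ee^{-1}=\Om(U)-\ee F\curl v\cdot\n\theta
\label{defq}
\end{equation}
solves
\begin{equation}
(D_t-\nu\D)q=2\ee\nu F\div\big(\d_j\theta\ \d_j\curl v\big).
\label{eqq}
\end{equation}
The right-hand side may be of order $\ee$ during a time of order $1/\nu$, so the maximum principle is of no use. We absorb it in the dissipation instead.

\begin{prop}\label{PropPV}
Let $p=2l\leq\la+4$, where $l$ is an odd positive integer. At any time at which $U$ is controlled and $a\leq\mu^{22}$,
$$
\frac d{dt}\|q\|_{L^p}^2\leq\mu^{38}.
$$
\end{prop}

\textbf{Proof:} We may assume that $q\neq0$. Choose in \eqref{defw} the weight $\rho=|q|^{l-1}/\|q\|_{L^p}^{l-1}$. It is admissible, since $\|\rho u\|_{L^2}\leq\|u\|_{L^p}$ by H\"older's inequality. Multiplying \eqref{eqq} by $q^{p-1}$, we get
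\begin{equation}
\frac12\frac d{dt}\|q\|_{L^p}^2+\nu(p-1)\|\rho\n q\|_{L^2}^2\leq C\ee\nu(p-1)\la^2\|\rho\n q\|_{L^2}\|\rho\n^2U\|_{L^2}.
\label{Lp}
\end{equation}
For real $x,y$ and odd $l$, one has $|x|^{l-1}|y-x|\leq2|y^l-x^l|$. It follows that
$$
[q]\leq2\frac{\|\n(q^l)\|_{L^2}}{\|q\|_{L^p}^{l-1}}+\mu^{20}\|q\|_{L^2}\leq p\|\rho\n q\|_{L^2}+C\la^2\mu^{20}.
$$
Now write $U=\Psi(G)+d+(1-J)U$. By \eqref{propw}, Bernstein's inequality and Lemma \ref{LemZ}, the last two terms contribute at most $C\mu^{20}$ to $[\n U]$. Moreover $\n G=Jm(D)\Om(U)$ with $m$ of order zero. So \eqref{slow3}, Lemma \ref{LemW}, \eqref{defq} and \eqref{propw} give
$$
[\n U]\leq C\la[\Om(U)]+C\mu^{20}\leq C\la[q]+C\ee\la^3[\n U]+C\mu^{20}.
$$
We absorb the middle term and obtain
$$
\|\rho\n^2U\|_{L^2}\leq C[\n U]\leq C\la^2\|\rho\n q\|_{L^2}+\mu^{19}.
$$
We insert this in \eqref{Lp}. Since $\ee\la^4$ is small, Young's inequality concludes the proof. $\blacksquare$

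\subsection{A criterion for global existence}

The two previous propositions show that a solution which is balanced at one instant is global.

\begin{prop}\label{PropGlob}
Let $M_0\geq1$, and assume \eqref{Hyp} with $\la$ large in terms of $M_0$. Let $U$ be a maximal solution with $f=0$. Let $t_0\geq\tau$ be such that $t_0+\tau<T^*$ and $\|U\|_E\leq\la^2$ on $[0,t_0+\tau]$. Assume either that $t_0\geq t_1+\tau$, or that $U(0)$ has spectrum in $\{|\xi|\leq K_0/2\}$. If
$$
\|U(t_0)\|_{L^2}+\|\Om(U(t_0))\|_Y\leq M_0\qquad\mbox{and}\qquad a(t_0)\leq\mu^{30},
$$
then $T^*=\infty$, and for all $t\geq t_0$,
\begin{equation}
\|U\|_{H^1}+\|\Om(U)\|_{L^\infty}\leq CM_0,\qquad\|\n U\|_{L^\infty}\leq CM_0\la,
\label{glob1}
\end{equation}
and $\|\cP U\|_{L^2}\leq3\ee\la^{19}$. Moreover,
\begin{equation}
a(t)\leq Ca(t_0)+\negl\qquad\mbox{for }t_0\leq t\leq t_0+\mu^{-15}.
\label{glob2}
\end{equation}
\end{prop}

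\textbf{Proof:} \emph{Step 1: up to time $t_0+\mu^{-15}$.} Let $T<T^*$ satisfy $t_0\leq T-\tau\leq t_0+\mu^{-15}$, and suppose that $\|U\|_E\leq\la^2$ on $[0,T]$. By Lemma \ref{LemSm}, $U$ is controlled on $[t_0-\tau,T]$. By Proposition \ref{PropAct}, there is a positive number $\delta=\negl$ such that $\cJ=\cI+\delta$ satisfies, on $[t_0,T-\tau]$,
$$
ca^2\leq\cJ\leq Ca^2+2\delta,\qquad\cJ'\leq C\mu^{-14}\cJ^{3/2}+\delta.
$$
Initially $\cJ(t_0)\leq C\mu^{60}$. As long as $\cJ\leq\mu^{59}$ we have $\cJ'\leq\mu^{15}\cJ+\delta$, and so $\cJ\leq3(\cJ(t_0)+\mu^{-15}\delta)$. By continuity this bound holds on $[t_0,T-\tau]$. On this interval we thus have \eqref{glob2}, and in particular $a\leq\mu^{29}$.

Apply Proposition \ref{PropPV} with the exponent $2$, and with an admissible $p\in[\la,\la+4]$. Since $\|q-\Om(U)\|_Y\leq C\ee\la^4$, we obtain $\|\Om(U)\|_{L^2\cap L^p}\leq CM_0$ on $[t_0,T-\tau]$. We have $\Om(G)=J\Om(U)$ and $K^{3/p}\leq e^{3/2}$. Bernstein's inequality and Lemma \ref{LemLog} therefore give, on the same interval,
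$$
\|\n G\|_{L^2}+\|\Om(G)\|_{L^\infty}\leq CM_0,\qquad\|\n G\|_{L^\infty}\leq CM_0\la.
$$
Every time in $[t_0,T]$ is within $\tau$ of this interval. So \eqref{comp2} and the energy identity give \eqref{glob1} on $[t_0,T]$. In particular $\|U\|_E\leq CM_0\la<\la^2$ there. By continuity, the solution exists and satisfies all these bounds with $T=t_0+\mu^{-15}+\tau$. Up to time $t_0+\mu^{-15}$, the identity $\cP U=(\Psi(G)-G)+d+(1-J)\cP U$ also gives $\|\cP U\|_{L^2}\leq2\ee\la^{19}$.

\emph{Step 2: large times.} By the energy identity and $\nu\geq\mu$, there is a time $t_*\in[t_0,t_0+\mu^{-15}]$ with $\|\n U(t_*)\|_{L^2}\leq M_0\mu^7$. We use the classical inequality
$$
\frac12\frac d{dt}\|\n U\|_{L^2}^2+\nu\|\n^2U\|_{L^2}^2\leq C\|U\|_{L^2}^{\frac12}\|\n U\|_{L^2}^{\frac12}\|\n^2U\|_{L^2}^2.
$$
As $CM_0\mu^{7/2}<\nu/2$, it implies that for $t\geq t_*$,
$$
\|\n U(t)\|_{L^2}^2+\nu\int_{t_*}^t\|\n^2U\|_{L^2}^2\leq M_0^2\mu^{14}.
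$$
As long as $\|U\|_E\leq\la^2$, the solution is controlled, and so $\|\n U\|_Y\leq CK^{3/2}M_0\mu^7+\negl\leq1$. Hence $T^*=\infty$ and \eqref{glob1} holds for all $t\geq t_0$. Finally, after time $t_*$ the norm $\|\cP U\|_{L^2}$ increases by at most
$$
\int_{t_*}^\infty\|v\cdot\n U\|_{L^2}\leq C\int_{t_*}^\infty\|\n U\|_{L^2}^{\frac32}\|\n^2U\|_{L^2}^{\frac12}\leq CM_0^2\nu^{-1}\mu^{\frac72}\leq\ee.\qquad\blacksquare
$$

\section{Proof of Theorem \ref{ThA}}\label{SecA}

In both cases of the theorem, \eqref{Hyp} holds when $\ee$ is small. In this section the constants may depend on $f$, but not on $\ee$ or $\nu$. The solution, extended by zero for $t<0$, is smooth in time with values in $H^\infty$. All its derivatives vanish at $t=0$. We show that it is balanced when the force has stopped.
\\

\emph{Step 1: uniform bounds on $[0,T_f+1]$.} Suppose that $\|U\|_{H^3}\leq B_1$ on $[0,T]$, where $T\leq T_f+1$. By \eqref{Hs}, $\|U\|_{H^5}\leq C(B_1)$. The function $\d_tU$ solves the linearized system with zero initial data and force $\d_tf$. The penalized term does not appear in its energy estimates, so $\|\d_tU\|_{H^3}\leq C(B_1)$. From the identity
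$$
\cL U=\ee\PP(f+\nu\D U-\d_tU-v\cdot\n U)
$$
and from \eqref{gap}, we deduce that $\|\cP U\|_{H^3}\leq C(B_1)\ee$.

In the presence of the force, \eqref{eqq} becomes $(D_t-\nu\D)q=\Om(f)+r$, with $\|r\|_Y\leq C(B_1)\ee$. If $\ee$ is small in terms of $B_1$, the maximum principle and the $L^2$ estimate give $\|\Om(U)\|_Y\leq C$, where $C$ does not depend on $B_1$. By Lemma \ref{LemLog},
$$
\|\n U\|_{L^\infty}\leq\|\n\cQ U\|_{L^\infty}+1\leq C\log(e+\|U\|_{H^3}).
$$
Then \eqref{Hs} bounds $\|U\|_{H^3}$ on $[0,T]$ independently of $B_1$. Choose $B_1$ larger than this bound, and then $\ee$ small. By continuity the solution exists on $[0,T_f+1]$, and on this interval
\begin{equation}
\|U\|_{H^5}+\|\d_tU\|_{H^3}\leq C,\qquad\|\cP U\|_{H^3}\leq C\ee.
\label{unif}
\end{equation}

\emph{Step 2: higher derivatives.} Let $y_k(t)=\max_{|\alpha|=k}\|\d_{t,x}^\alpha U(t)\|_{H^3}$. By \eqref{unif}, $y_1\leq b$ for some constant $b\geq1$. For $k\geq2$, the $H^3$ energy estimate for $\d_{t,x}^\alpha U$ gives
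\begin{equation}
y_k(t)\leq C\int_0^t\Big(\max_{|\alpha|=k}\|\d_{t,x}^\alpha f\|_{H^3}+\sum_{i=1}^k\binom kiy_i\,y_{k+1-i}\Big)dt'.
\label{yk}
\end{equation}
This inequality is linear in $y_k$. By induction, $y_k\leq C_k$ on $[0,T_f+1]$.

Assume now \eqref{Gevf}, so that the force term is at most $B_2^k(k!)^2$ for some $B_2$. We claim that, for $\gamma$ large enough,
$$
y_k(t)\leq b\,(k!)^2(\gamma e^{\gamma t})^{k-1}\qquad\mbox{for all }k\geq1.
$$
We have
$$
\sum_{i=1}^k\binom ki(i!)^2\big((k+1-i)!\big)^2\leq k\,(k!)^2\sum_{i=1}^k(k+1)\binom{k+1}i^{-1}\leq Ck\,(k!)^2.
$$
Let $k\geq2$, and suppose that the claim holds on $[0,t]$ up to order $k$. Then \eqref{yk} gives
$$
y_k(t)\leq C(k!)^2\big(B_2^k+b^2\gamma^{-1}(\gamma e^{\gamma t})^{k-1}\big).
$$
For $\gamma$ large, independently of $k$, this is at most half of the claimed bound. Since $y_k(0)=0$, the claim follows by continuity in $t$ and induction on $k$. Thus $y_k\leq C^{k+1}(k!)^2$.
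\\

\emph{Step 3: the flow is balanced.} Assume \eqref{Gevf}. For $m\leq n$ put
$$
|h|_{(m)}=\sum_{|\alpha|\leq m}\frac{(c/n)^{|\alpha|}}{\alpha!}\sup_{[0,T_f+1]}\|\d_{t,x}^\alpha h\|_{H^3}.
$$
By Step 2, $|U|_{(n)}\leq C$ if $c$ is small. Leibniz's formula gives $|D_th|_{(m-1)}\leq Cn^2|h|_{(m)}$. Hence $\|D_t^kU\|_{L^2}\leq C(Cn^2)^k$ for $k\leq n$. In the Lagrangian variables based at $t_0=T_f+\frac12$, this reads
$$
\|\d_s^kV\|_{L^2}\leq C(C\ee n^2)^k\leq C(2S)^{-k}\qquad\mbox{for }k\leq n,\ |s|\leq S/4.
$$
So $V$ differs by $O(2^{-n})$ from its Taylor polynomial of degree $n-1$, whose norm $\tn\cdot\tn_{L^2}$ is bounded. By \eqref{F2}, $W(t_0)=\Pi V=\negl$.

Without \eqref{Gevf}, we use a Taylor expansion of fixed order $k$, and get $\|W(t_0)\|_{L^2}\leq C_kR(\ee S)^k+\negl$. If $\nu\geq\ee^\beta$, this is at most $\mu^{31}$ for $k$ large in terms of $\beta$ and for $\ee$ small.

We now take $T_f$ as the origin of time, after which there is no force. By \eqref{unif} and Lemma \ref{LemSm}, $U$ is controlled on $[t_0-\tau,t_0+\tau]$. In both cases \eqref{aW} gives $a(t_0)\leq\mu^{30}$. Proposition \ref{PropGlob} yields global existence and the stated bounds for $t\geq t_0$. For $t\leq t_0$ they follow from \eqref{unif}. $\blacksquare$

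\section{Proof of Theorem \ref{ThB}}\label{SecB}

The function $M^{-1}U(t/M,x)$ solves the same system with parameters $(M\ee,\nu/M)$, and this change leaves $\mu$ invariant. We may therefore assume that $M=1$ and that \eqref{Hyp} holds.
\\

\emph{Step 1: the balanced datum.} Let $K_1=\la^{-2}K_0$. The field $G_\mu=\chi(D/K_1)G$ satisfies $\|G_\mu\|_{H^1}+\|\Om(G_\mu)\|_Y\leq C$ and $\|G_\mu\|_E\leq C\la$. Apply Proposition \ref{PropSlow} to $zG_\mu$, for complex $z$ with $|z|<3$. The Picard iterates starting from $0$ are polynomials in $z$, and they converge uniformly. By induction, their coefficient of $z^k$ has spectrum in $\{|\xi|\leq2kK_1\}$. Consequently
$$
\Psi(zG_\mu)=zG_\mu+\sum_{k\geq1}z^k\psi_k,
$$
where $\psi_k=\cP\psi_k$ is real and has spectrum in this ball. On the torus it has zero mean, as $N$ does. By \eqref{slow3} and Cauchy's inequality, $\|\psi_k\|_E\leq2^{-k}\ee\la^{19}$. We define
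$$
U_0^b=G_\mu+\sum_{k=1}^n\psi_k.
$$
Then $\cQ U_0^b=G_\mu$ and $\|\cP U_0^b\|_E\leq\ee\la^{19}$. The spectrum of $U_0^b$ lies in $\{|\xi|\leq K_0/2\}$, and its imbalance is $\negl$.
\\

\emph{Step 2: the solution $U^b$ with datum $U_0^b$.} As long as $t\leq2\tau$ and $\|U^b\|_E\leq\la^2$, this solution is controlled, by Lemma \ref{LemSm}. Then \eqref{comp2}, with base time $0$, gives the bounds \eqref{glob1} with $M_0=C$. By continuity they hold on $[0,2\tau]$. On this interval we also have
$$
\|\cP U^b\|_{L^2}\leq\ee\la^{19}+\int_0^{2\tau}\|v^b\cdot\n U^b\|_{L^2}\leq2\ee\la^{19}.
$$
In the Lagrangian variables based at time $0$, \eqref{comp1} gives $V=\bar V+\negl$ for $0\leq s\leq S/2$. By the group property of the flow,
$$
W\big(\tau,X(S/4,\cdot)\big)=\Pi\big(V(S/4+\cdot)\big)=\Pi\big(\bar V(S/4+\cdot)\big)+\negl.
$$
When $\bar V(S/4+s)$ is expanded in powers of $2s/S$, the norms of the coefficients have sum at most $\tn\bar V\tn_{L^2}$. So $W(\tau)=\negl$ by \eqref{F2}, and the imbalance at time $\tau$ is $\negl$ by \eqref{aW}. Proposition \ref{PropGlob} applies with $t_0=\tau$. The solution $U^b$ is global and satisfies the bounds of that proposition for all $t\geq0$. By \eqref{glob2}, its imbalance at time $2t_1$ is $\negl$.
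\\

\emph{Step 3: neighbouring data.} Let $\|U_0-U_0^b\|_{H^3}\leq\mu^{31}$. As long as $t\leq3t_1$ and $\|U\|_E\leq\la^2$, the $L^2$ estimate for the difference and \eqref{Hs} give
$$
\|U-U^b\|_{L^2}\leq2\mu^{31},\qquad\|U\|_{H^3}+\|U^b\|_{H^3}\leq CK_0^2\leq\mu^{-1},
$$
because $t_1\la^2$ is small. By interpolation, $\|U-U^b\|_E\leq C\mu^{31/6-5/6}\leq\mu$. By continuity these estimates hold on $[0,3t_1]$, and they give the bounds of the theorem there.

By the Lipschitz bound in \eqref{slow3}, the imbalance of $U$ at time $2t_1$ is at most $C\mu^{31}\leq\mu^{30}$. Proposition \ref{PropGlob}, with $t_0=2t_1$, concludes the proof. $\blacksquare$

\section{Appendix: two lemmas on Fourier multipliers}

We denote by $\dot\D_j$ the usual dyadic blocks, with spectrum in $\{\frac342^j\leq|\xi|\leq\frac832^j\}$; see \cite{BCD}. Suppose that
\begin{equation}
|\d^\alpha m(\xi)|\leq C|\xi|^{-|\alpha|}\qquad\mbox{for }|\alpha|\leq3.
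\label{Mikh}
\end{equation}
Then the kernel $k_j$ of $\dot\D_jm(D)$ satisfies
\begin{equation}
\int_{\R^3}(1+2^j|y|)\big(|k_j(y)|+2^{-j}|\n k_j(y)|\big)\,dy\leq C.
\label{ker}
\end{equation}
On the torus, we let the same kernels act on periodic functions.

\begin{lem}\label{LemLog}
Under \eqref{Mikh}, for every $B\geq2$,
$$
\|m(D)u\|_Y\leq C\|u\|_Y\log B+C\min\big(B^{-1}\|\n u\|_{L^\infty},\ B^{-\frac12}\|u\|_{H^2}\big).
$$
In particular, $\|m(D)u\|_Y\leq C\la\|u\|_Y+C\mu\|\n u\|_{L^\infty}$.
\end{lem}

\textbf{Proof:} Only the $L^\infty$ norm has to be estimated. The frequencies below $1$ contribute at most $C\|u\|_{L^2}$. By \eqref{ker}, each block with $1\leq2^j\leq B$ contributes at most $C\|u\|_{L^\infty}$. Each higher block contributes at most $C\min(2^{-j}\|\n u\|_{L^\infty},2^{-j/2}\|u\|_{H^2})$. $\blacksquare$
\\

The next lemma requires no regularity or doubling property of the weight $\rho$.

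\begin{lem}\label{LemW}
If $m$ satisfies \eqref{Mikh} and vanishes for $|\xi|\geq4K$, then $[m(D)u]\leq C\la[u]$.
\end{lem}

\textbf{Proof:} By \eqref{propw} and Bernstein's inequality, the frequencies $|\xi|\leq C\mu^{20}$ contribute at most $C\mu^{20}\|u\|_{L^2}$. At most $C\la$ dyadic blocks remain. For each of them,
$$
k_j*u(x+h)-k_j*u(x)=\int\big(k_j(y+h)-k_j(y)\big)\big(u(x-y)-u(x)\big)\,dy.
$$
We multiply by $\rho(x)$ and take the $L^2$ norm in $x$. The result is at most
$$
[u]\int|k_j(y+h)-k_j(y)|\,|y|\,dy\leq C|h|\,[u].
$$
The last inequality follows from \eqref{ker}, by the mean value formula if $|h|\leq2^{-j}$, and by the triangle inequality otherwise. Summing over the blocks gives the result. $\blacksquare$

\end{document}
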